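\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{thmtools,thm-restate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{observation}{Observation}

\title{Online Machine Minimization without Migration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider preemptive jobs with hard deadlines that arrive online and must be
completed on as few identical machines as possible, with no job moving between
machines. Offline, forbidding migration costs a constant factor. Online, Chen,
Megow and Schewior (SPAA 2016) proved a deterministic lower bound of
$\Omega(\log n)$ for $n$ jobs and gave algorithms for special classes of
instances. The general case remained open.

We determine the optimal competitive ratio up to a constant factor. If the
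optimum uses $m\ge2$ machines and the processing times are within a factor $P$
of each other, the ratio is $\Theta(\min\{\log(2n/m),\log\log 4P\})$. The
algorithm is deterministic and assigns each job on arrival, and the lower bound
holds for randomized algorithms. On laminar instances the algorithm is
$O(1)$-competitive, which improves the known $O(\log m)$. With speed
$1+\varepsilon$, we show that $\Theta(m\log\log(1/\varepsilon))$ machines are
necessary and sufficient, which improves the known $O(m/\varepsilon^2)$.
\end{abstract}

\section{Introduction}

Machine minimization is a basic problem of real-time scheduling. Each of $n$
jobs has a release time $r_j$, a deadline $d_j$ and a processing time $p_j$.
Jobs may be preempted, and all deadlines must be met on as few identical
machines as possible. If a preempted job may \emph{migrate} to another machine,
the optimal number $m$ of machines can be found by a flow
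computation~\cite{Horn74}. In the online setting a job is revealed only at its
release time.

Moving a job is often expensive or impossible, so it is natural to ask for a
\emph{non-migratory} schedule, in which each job stays on one machine. Offline
this restriction is mild. Kalyanasundaram and Pruhs~\cite{KP01} showed that
$6m-5$ machines suffice, and Megow and Zondervan~\cite{MZ26} recently obtained
the tight bound $2m-1$. Online it is not mild. Chen, Megow and
Schewior~\cite{CMS16} showed that every deterministic non-migratory algorithm
can be forced to use $\Omega(\log n)$ machines when $m=3$. They also gave an
$O(\log m)$-competitive algorithm for \emph{laminar} instances, in which any two
time windows are nested or disjoint, and $O(1)$-competitive algorithms for
agreeable deadlines and for jobs that are short relative to their windows.

For general instances much less was known. Giving each size class its own
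machines yields a ratio of $O(\log P)$, where $P=\max_jp_j/\min_jp_j$
(compare~\cite{Saha13}). Chan, Lam and To~\cite{CLT05} showed that
$O(m/\varepsilon^2)$ machines of speed $1+\varepsilon$ suffice. At unit speed, to
our knowledge, no ratio sublinear in $n$ was known. This leaves the question of
how much an online algorithm loses by giving up migration.

\subsection{Our Results}

The \emph{window} of job $j$ is $I_j=[r_j,d_j)$, its length is $w_j=d_j-r_j$,
and the \emph{laxity} of $j$ is $\ell_j=w_j-p_j$. Let $\rho=\min_j\ell_j/w_j$,
with $1/\rho=\infty$ if $\rho=0$. Logarithms are to base $2$.

The obvious algorithm puts each job on the first machine that can still meet all
its deadlines. It may use $n/2$ machines when $m=2$
(Appendix~\ref{app:naive}). Our main result is that First-Fit with a more
cautious admission test is $O(\log n)$-competitive.

\begin{restatable}{theorem}{thmupper}\label{thm:upper}
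There is a deterministic polynomial-time online algorithm that assigns every job
irrevocably to a machine at its release time, meets all deadlines, and uses
\[
O\Big(m\cdot\min\Big\{\log\frac{2n}{m},\ \log\log 4P,\
\log\log\frac4\rho\Big\}\Big)
\]
machines. On laminar instances it uses $O(m)$ machines. It needs no advance
knowledge of $m$, $n$, $P$ or $\rho$.
\end{restatable}

This bound is tight in all parameters simultaneously, even if the algorithm may
randomize and may postpone its assignments. The condition $m\ge2$ below is
necessary, since Earliest Deadline First is optimal on one machine.

\begin{restatable}{theorem}{thmlower}\label{thm:lower}
Let $n\ge m\ge2$, $P\ge1$ and $0<\varepsilon\le1/4$. For every randomized
non-migratory online algorithm whose machines have speed at most
$1+\varepsilon$, there is an instance on which it uses
\[
\Omega\Big(m\cdot\min\Big\{\log\frac{2n}{m},\ \log\log 4P,\
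\log\log\frac4\varepsilon\Big\}\Big)
\]
machines in expectation. The instance has at most $n$ jobs, processing time
ratio at most $P$, $\rho\ge\varepsilon$, and a non-migratory schedule on $m$
machines of unit speed.
\end{restatable}

Thus the optimal ratio is $\Theta(\log n)$ in terms of $n$ and
$\Theta(\log\log P)$ in terms of $P$, whether or not the optimum may migrate.
The two theorems also determine the trade-off between speed and machines.

\begin{theorem}\label{thm:speed}
For $m\ge2$ and $0<\varepsilon\le1/4$, $\Theta(m\log\log(1/\varepsilon))$
machines of speed $1+\varepsilon$ are necessary and sufficient to schedule,
online and without migration, all instances that are feasible on $m$ machines of
unit speed.
\end{theorem}

\subsection{Our Techniques}

Without migration, the problem is a kind of load balancing of temporary tasks.
We start from the idea of Azar, Buchbinder and Epshtein~\cite{ABE25} for load
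balancing with predicted durations. They decide according to \emph{pseudo
loads}, which overestimate every duration and are not corrected when a job
leaves early. Their analysis rests on the fact that all known jobs have already
started, so in a snapshot taken at an arrival the future pseudo load is
non-increasing.

In our problem durations are known, and we overestimate them on purpose. A short
job $i$ that joins the machine of a long job $j$ reserves twice its own window
out of the laxity of $j$. The reservation is never returned. In every snapshot
the future reservations of $j$ form one interval that starts at the present, and
a new job that fits in this interval is admitted for free. Hence, if $j$ refuses
a job, every longer job that $j$ has paid for is already over. This is what
allows us to bound the number of refusals by $O(m)$, for jobs of all lengths at
once.

A job must also be kept from spending its laxity too early. We therefore release
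the laxity gradually, as credit. The credit is the increase of a potential that,
like the pseudo load, ignores actual completions. The power-sum potential
of~\cite{ABE25} loses a logarithmic factor that we cannot afford, so we use a
different one. Its analysis uses the snapshot property with time reversed:
windows that contain the present have nested pasts.

What remains are pairs of jobs that we never place together. They form a digraph
of out-degree $O(m)$, and Irani's counting argument for First-Fit
coloring~\cite{Irani94} gives the only logarithmic loss.

\subsection{Related Work}

Online machine minimization with migration was studied by Phillips, Stein, Torng
and Wein~\cite{PSTW02}, who proved a ratio of $O(\log P)$. Chen, Megow and
Schewior~\cite{CMS18} obtained $O(\log m)$ in general and $O(1)$ on laminar and
agreeable instances. Azar and Cohen~\cite{AC18} improved the general ratio to
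$O(\log m/\log\log m)$, and Im, Moseley, Pruhs and Stein~\cite{IMPS17} to
$O(\log\log m)$. For unit jobs the optimal deterministic ratio is
$e$~\cite{DMPY14}. Without migration, $m$ machines of speed $3+2\sqrt2$ suffice
online~\cite{CLT05}.

Several of our ingredients come from earlier work. Rationing the laxity of a job
and ordering jobs by release time are from~\cite{CMS16,CMS18}, and
Lemma~\ref{lem:opt} is modeled on their lower bound for the optimum.
Lemma~\ref{lem:mono} is a standard uncrossing argument (see~\cite{Topkis78}).
For jobs with large laxity we use the dispatching rule of Avrahami and
Azar~\cite{AA03}. Our lower bound refines the nested recursion of~\cite{CMS16},
following the lower bounds for online coloring of trees and chordal
graphs~\cite{GL88,AS17}.

\section{Preliminaries}

Jobs are numbered $1,\dots,n$ by release time. Jobs with the same release time
are revealed together, and we number and handle them in order of non-increasing
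window length. We assume $0<p_j\le w_j$. A schedule is \emph{feasible} if each
job $j$ is processed for $p_j$ time within $I_j$, never on two machines at once.
The cost of an algorithm is the number of machines it ever uses. We write $|Y|$
for the length of a set of times, $z^+=\max\{z,0\}$, and $w(T)=\sum_{i\in T}w_i$
for a set $T$ of jobs.

Job $j$ is \emph{tight} if $p_j>w_j/16$, and \emph{loose} otherwise. For distinct
tight jobs we use two relations.
\begin{itemize}
\item We write $i\to j$ if $I_i\cap I_j\ne\emptyset$, $w_i\le w_j$ and
$\ell_j<8w_i$. Two jobs \emph{conflict} if $i\to j$ or $j\to i$.
\item Job $j$ \emph{covers} $i$ if $r_j\le r_i-w_i$ and $r_i<d_j$. In this case
$j<i$, $r_i\in I_j$ and $w_i<w_j$.
\end{itemize}

\begin{observation}\label{obs:sparse}
Suppose the instance is feasible on $m$ machines, and let $I$ be an interval of
length $x>0$. At most $560m$ tight jobs $j$ satisfy $I_j\cap I\ne\emptyset$,
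$w_j\ge x$ and $\ell_j<16x$. In particular, for every $i$ at most $560m$ jobs
$j$ have $i\to j$.
\end{observation}

\begin{proof}
Extend $I$ by $17x$ on both sides to an interval $I'$ of length $35x$. Fix a
feasible schedule and a job $j$ as in the statement. If $I_j\subseteq I'$, then
$j$ is processed for $p_j>x/16$ time in $I'$. Otherwise $|I_j\cap I'|\ge17x$, so
$j$ is processed for at least $17x-\ell_j>x$ time in $I'$. The machines supply
$35mx$ time in $I'$, so there are at most $16\cdot35m$ such jobs. For the last
claim take $I=I_i$.
\end{proof}

Throughout, $K=561m$.

\section{Upper Bounds}\label{sec:upper}

This section proves our main result.

\thmupper*

\subsection{Tight Jobs}\label{sec:tight}

We begin under two assumptions, which Subsection~\ref{sec:remove} removes.
\begin{enumerate}
\item\label{as:tight} All jobs are tight.
\item\label{as:m} The algorithm is given a number $m$ of machines on which the
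instance is feasible.
\end{enumerate}
The algorithm uses the following rule, which we construct in
Section~\ref{sec:credit}. The rule depends only on the jobs, and not on their
assignment.

\begin{restatable}{lemma}{lemcredit}\label{lem:credit}
Under Assumptions~\ref{as:tight} and~\ref{as:m}, at the arrival of each job $i$
one can compute in polynomial time a \emph{credit} $c_j(i)\ge0$ for every $j<i$,
such that:
\begin{enumerate}
\item[(i)] for every $j$, $\sum_ic_j(i)\le\ell_j/8$;
\item[(ii)] for every $i$, fewer than $4K$ of the jobs $j$ that cover $i$ have
$c_j(i)<w_i/(2K)$.
\end{enumerate}
\end{restatable}

\paragraph{The Assignment Algorithm}
The \emph{pseudo window} of job $i$ is $\tilde I_i=[r_i,r_i+2w_i)$. Every job $j$
keeps a \emph{balance} $\beta_j$ and a set $Y_j$ of \emph{reserved} times.
Initially
\[
\beta_j=\ell_j/4,\qquad Y_j=[r_j,\ r_j+\ell_j/4).
\]
When job $i$ arrives, an earlier job $j$ is \emph{liable} for $i$ if
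\[
r_i<d_j,\qquad 8w_i\le\ell_j,\qquad I_i\not\subseteq Y_j .
\]
The algorithm performs three steps.
\begin{enumerate}
\item Add $c_j(i)$ to $\beta_j$ for every $j<i$.
\item Say that $j$ \emph{refuses} $i$ if $j$ is liable for $i$ and
$\beta_j<w_i$. Assign $i$ to the first machine on which no job conflicts with
$i$ and no job refuses $i$.
\item Every liable job $j$ on that machine \emph{pays} for $i$: it sets
$\beta_j\gets\beta_j-w_i$ and $Y_j\gets Y_j\cup\tilde I_i$.
\end{enumerate}
At any time $t$, each machine considers its unfinished jobs whose windows contain
$t$, and runs one with the shortest window. Note that balances are never
negative and that reserved sets only grow.

\begin{lemma}\label{lem:feasible}
Every job meets its deadline.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:credit}(i), job $j$ pays at most $\ell_j/4+\ell_j/8$ in total.
A payment of $w_i$ adds at most $2w_i$ to $|Y_j|$. So the final set $Y_j$ has
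length at most $\ell_j/4+2\cdot3\ell_j/8=\ell_j$.

Suppose that $j$ is unfinished at a time $t\in I_j$ and its machine runs another
job $i$. Then $t\in I_i$ and $w_i\le w_j$. The two jobs do not conflict, so
$8w_i\le\ell_j$. If $i<j$, then $t<d_i\le r_j+\ell_j/8$, so $t\in Y_j$. If $i>j$,
then at the arrival of $i$ either $I_i\subseteq Y_j$ already held or $j$ paid for
$i$, and again $t\in Y_j$. Hence $j$ waits for at most $\ell_j$ time within
$I_j$.
\end{proof}

The next lemma is where the overestimate and the snapshot property are used.

\begin{lemma}\label{lem:refuse}
For every job $v$, the jobs that refuse $v$ lie on at most $15K$ machines.
\end{lemma}

\begin{proof}
Let $t=r_v$ and $x=w_v$. Form a set $B$ by choosing one refusing job from every
machine that has one. At the moment of refusal, each $j\in B$ satisfies
\[
d_j>t,\qquad \ell_j\ge8x,\qquad [t,t+x)\not\subseteq Y_j,\qquad \beta_j<x .
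\]
We follow this fixed set $B$ from the start of the execution up to that moment.
The \emph{deficit} of $j\in B$ is $\delta_j=(2x-\beta_j)^+\in[0,2x]$, taken to be
$0$ before $j$ arrives. Since $\ell_j/4\ge2x$, the deficit is $0$ until the first
payment of $j$. Let $\Delta=\sum_{j\in B}\delta_j$. We show that
$\Delta\le(14K+2)x$ throughout. At the moment of refusal every deficit exceeds
$x$, so this gives $|B|\le14K+2\le15K$.

The sum $\Delta$ grows only when some $j'\in B$ pays for a job $i<v$. The members
of $B$ are on different machines, so only one of them pays, and $\Delta$ grows by
at most $u=\min\{w_i,2x\}$. It is therefore enough to prove the following: if
$\Delta>14Kx$ just before such a job $i$ arrives, then Step~1 for $i$ lowers
$\Delta$ by at least $u$.

The pseudo window $\tilde I_i$ starts no later than $t$ and stays in $Y_{j'}$
forever. Since $[t,t+x)\not\subseteq Y_{j'}$ at the moment of refusal,
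\begin{equation}\label{eq:snapshot}
r_i+2w_i<t+x .
\end{equation}

We claim that every $j\in B$ with a positive deficit just before the arrival of
$i$ either covers $i$ or satisfies $i\to j$. Such a job has paid for some $i'$
with $j<i'<i$. We have $I_{i'}\not\subseteq[r_j,r_j+\ell_j/4)$ and
$w_{i'}\le\ell_j/8$, so $r_i-r_j\ge r_{i'}-r_j>\ell_j/8$. Also $r_i\le t<d_j$. So
if $j$ does not cover $i$, then
\[
w_i>r_i-r_j>\ell_j/8\ge x .
\]
Inequality~\eqref{eq:snapshot} now gives $d_i=r_i+w_i<t+x-w_i<t<d_j$. Hence
$I_i\subseteq I_j$ and $\ell_j<8w_i$, so $i\to j$. This proves the claim.

By the claim, Observation~\ref{obs:sparse} and Lemma~\ref{lem:credit}(ii), all
but at most $5K$ of the jobs with a positive deficit receive credit at least
$w_i/(2K)$. Let $B'$ be the set of those that do. Step~1 lowers $\Delta$ by at
least
\begin{align}
\sum_{j\in B'}\min\Big\{\delta_j,\frac{w_i}{2K}\Big\}
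&\ge\frac{u}{4Kx}\sum_{j\in B'}\delta_j\label{eq:drain1}\\
&\ge\frac{u}{4Kx}\,(14Kx-5K\cdot2x)=u.\label{eq:drain2}
\end{align}
Inequality~\eqref{eq:drain1} holds term by term: $u\le2x$ gives
$u\delta_j/(4Kx)\le\delta_j$, while $u\le w_i$ and $\delta_j\le2x$ give
$u\delta_j/(4Kx)\le w_i/(2K)$. Inequality~\eqref{eq:drain2} holds because each
excluded job has deficit at most $2x$.
\end{proof}

\begin{lemma}\label{lem:count}
Divide the machines into consecutive blocks of $19K$ machines, numbered
$0,1,2,\dots$. If a block $k\ge1$ receives a job, then
\[
3^kK\le n\qquad\text{and}\qquad 2^k\le6+\log\min\{P,1/\rho\}.
\]
On a laminar instance only block $0$ receives jobs.
\end{lemma}

\begin{proof}
Let $N_k$ be the set of jobs in block $k$. Suppose that $j$ is assigned beyond
block $k$. Then all $19K$ machines of block $k$ were unavailable to $j$. At most
$15K$ of them held a job that refused $j$, and at most $K$ held a job $i$ with
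$j\to i$. Therefore
\begin{equation}\label{eq:witness}
\text{at least $3K$ jobs $i\in N_k$ satisfy $i<j$, $i\to j$ and $j\not\to i$.}
\end{equation}
The window of each of these jobs meets $I_j$ and starts no later than $r_j$, so
it contains $r_j$.

\emph{The bound in $n$.} Count the pairs $i\to j$ with $i\in N_k$ and
$j\in N_{k+1}$. By~\eqref{eq:witness} and Observation~\ref{obs:sparse},
$3K|N_{k+1}|\le K|N_k|$. If block $k\ge1$ receives a job, then
$|N_{k-1}|\ge3K$, and so $n\ge|N_0|\ge3^kK$.

\emph{The bounds in $P$ and $\rho$.} Let $w_{\min}$ be the smallest window
length, and let
\[
E_j=\big\{s\in\mathbb Z:\ \max\{\ell_j/16,\ w_{\min}/2\}<2^s\le w_j\big\}.
\]
This is a nonempty set of consecutive integers with maximum
$\lfloor\log w_j\rfloor$. Since $w_j<16p_j\le16Pw_{\min}$ and
$\ell_j\ge\rho w_j$, we have $|E_j|\le6+\log\min\{P,1/\rho\}$. By
Observation~\ref{obs:sparse} applied to $[t,t+2^s)$,
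\begin{equation}\label{eq:scale}
\text{for all $t$ and $s$, at most $K$ jobs $i$ have $t\in I_i$ and $s\in E_i$.}
\end{equation}
We show by induction that $|E_j|\ge2^k$ for all $j\in N_k$. The case $k=0$ is
clear. Let $j\in N_{k+1}$, and let $i$ be one of the jobs
in~\eqref{eq:witness}. The maximum $s$ of $E_i$ lies in $E_j$, because
$\ell_j/16<w_i/2<2^s\le w_j$. So either $E_i\subseteq E_j$ or
$\min E_j\in E_i$. By~\eqref{eq:scale} with $t=r_j$, the latter holds for at most
$K$ jobs $i$. Thus at least $2K$ of them have $E_i\subseteq E_j$. Each of these
sets has at least $2^k$ elements, and by~\eqref{eq:scale} each element of $E_j$
lies in at most $K$ of them. Hence $|E_j|\ge2^{k+1}$.

\emph{Laminar instances.} If $i<j$ and the windows meet, then
$I_j\subseteq I_i$ by our numbering of the jobs. If also $i\to j$, then
$w_i=w_j$, and $\ell_i<8w_j$ gives $j\to i$. So~\eqref{eq:witness} cannot hold,
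and no job is assigned beyond block $0$.
\end{proof}

\subsection{Removing the Assumptions}\label{sec:remove}

\paragraph{Removing Assumption~\ref{as:tight}}
Loose jobs are known to need only $O(m)$ machines~\cite{CMS16}. We include a
short proof in which jobs are assigned on arrival, using the rule
of~\cite{AA03}.

Set aside $6m$ machines for the loose jobs. A loose job has \emph{class} $s$ if
$2^s\le w_j<2^{s+1}$, and then $p_j<2^s/8$. Assign it to a machine that has so
far received the least total processing time from class $s$. The class-$s$ totals
of any two machines always differ by at most $2^s/8$. So from the class-$s$ jobs
released in any time interval, a machine receives at most the average plus
$2^s/4$.

Fix an interval $[a,a+x]$. A job whose window lies in this interval is released
in it and has a class $s$ with $2^s\le x$. All jobs of these classes that are
released in $[a,a+x]$ have windows inside $[a,a+3x]$, so their total processing
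time is at most $3mx$. On any one machine, the jobs with windows in $[a,a+x]$
therefore have total processing time at most
\[
\frac{3mx}{6m}+\sum_{s:\,2^s\le x}\frac{2^s}{4}\le x .
\]
When this holds for every interval, Earliest Deadline First meets all deadlines
on that machine~\cite{Horn74}.

\paragraph{Removing Assumption~\ref{as:m}}
We use standard doubling, and $m$ again denotes the true optimum. At each arrival
compute the optimum for the jobs seen so far, including the new one, and round it
up to a power of two, $g$. Whenever $g$ changes, start a new copy of the
algorithm with parameter $g$ on new machines. Give the job to the latest copy.
The jobs given to the copy with parameter $g$ are feasible on $g$ machines, so
all deadlines are met.

Let $L\ge1$ be the minimum in Theorem~\ref{thm:upper}, and let $g^*\in[m,2m)$ be
the last value of $g$. Passing to a subset of the jobs does not increase $n$, $P$
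or $1/\rho$, and it preserves laminarity. By Lemma~\ref{lem:count}, the copy with
parameter $g^*/2^q$ uses $O(2^{-q}m(L+q))$ machines, and $O(2^{-q}m)$ on a laminar
instance. Summing over $q\ge0$ gives $O(mL)$ and $O(m)$, respectively. This
proves Theorem~\ref{thm:upper}.\qed

\section{Lower Bounds}\label{sec:lower}

We now show that Theorem~\ref{thm:upper} cannot be improved.

\thmlower*

Let $h=\lfloor m/2\rfloor$. Define $\sigma_0=1/4$ and
$\sigma_{k+1}=\sigma_k^2/32$, so that $\sigma_k=2^{5-7\cdot2^k}$. We construct a
random instance $J_k$ together with a random \emph{critical time} $\tau$. A job
of $J_k$ is \emph{live} if $d_j>\tau$.

\paragraph{Sequence definition}
The instance $J_0$ consists of $h$ jobs with window $[0,1)$ and processing time
$3/4$. Its critical time is $1/2$. To build $J_{k+1}$, write $\sigma=\sigma_k$,
$\lambda=\sigma/8$ and $\sigma'=\sigma_{k+1}=\lambda\sigma/4$.
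\begin{enumerate}
\item Release a copy $A$ of $J_k$. Let $\tau_A$ be its critical time.
\item Release an independent copy $B$ of $J_k$, with time mapped by
$t\mapsto\tau_A+\lambda t$ and processing times scaled by $\lambda$. Let $\tau_B$
be the image of its critical time.
\item Toss a fair coin. On tails, set $\tau=\tau_B$. On heads, release a set $Z$
of $h$ jobs with window $[\tau_B,\tau_B+3\lambda)$ and laxity $\sigma'$, and set
$\tau=\tau_B+\lambda$.
\end{enumerate}
The instance $J_k$ has at most $h(2^{k+1}-1)\le m2^k$ jobs.

\begin{lemma}\label{lem:structure}
Every outcome of $J_k$ has the following properties.
\begin{enumerate}
\item[(a)] All windows lie in $[0,1]$, and $p_j,\ell_j\ge\sigma_k$ for all jobs.
\item[(b)] There is a live job, and every live job satisfies
$r_j+\ell_j+\sigma_k\le\tau\le r_j+p_j-\sigma_k$.
\item[(c)] There is a feasible non-migratory schedule on two groups of $h$
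unit-speed machines in which every live job is in the first group and finishes at
least $\sigma_k$ before its deadline.
\end{enumerate}
\end{lemma}

\begin{proof}
The properties hold for $J_0$. Assume them for $J_k$. Then
$\tau_A\le1-\sigma$ and $\tau_A\le\tau_B\le\tau_A+\lambda$. So all windows of $B$
and $Z$ lie in $[\tau_A,\tau_A+4\lambda]\subseteq[0,1]$. The processing times and
laxities in $B$ are at least $\lambda\sigma\ge\sigma'$, and a job of $Z$ has
processing time $3\lambda-\sigma'\ge\sigma'$. This proves~(a).

We have $\tau_A\le\tau\le\tau_A+2\lambda=\tau_A+\sigma/4$. So the live jobs of
$A$ stay live and satisfy~(b) with $\sigma'$. On tails, the other live jobs are
those of $B$, which satisfy~(b) with $\lambda\sigma\ge\sigma'$. On heads, all
deadlines of $B$ are at most $\tau_A+\lambda\le\tau$, and the other live jobs are
those of $Z$. They satisfy~(b) because
$2\sigma'\le\lambda\le3\lambda-2\sigma'$.

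For~(c), interrupt the schedule of $A$ at $\tau_A$ and delay the rest of it by
$4\lambda=\sigma/2$. Only live jobs of $A$ are affected, and they still finish at
least $\sigma/2$ early. Insert the schedule of $B$ into the gap. On tails this
proves~(c). On heads, exchange the two groups in the schedule of $B$. After
$\tau_B$ only live jobs of $B$ are processed, and they are now in the second
group. The first group runs $Z$ from $\tau_B$ without interruption. It finishes
within the gap, $\sigma'$ before the deadline of $Z$.
\end{proof}

\paragraph{Analysis}
Fix a deterministic algorithm with speed at most $1+\varepsilon$, where
$\varepsilon\le\sigma_k$. It must start every live job $j$ of $J_k$ before
$\tau$. Indeed, by~(b), the work that $j$ can receive after $\tau$ is at most
$(1+\varepsilon)(p_j-\sigma_k)<p_j$. So the set $X$ of machines that hold live
jobs does not depend on anything released at time $\tau$ or later. The same is
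true for a shifted and scaled copy of $J_k$.

\begin{lemma}\label{lem:force}
Let $\varepsilon\le\sigma_k$. Suppose that a shifted and scaled copy of $J_k$ is
presented after any fixed sequence of earlier jobs. Then the set $X$ of machines
holding its live jobs satisfies $\mathbb E|X|\ge h(1+k/2)$.
\end{lemma}

\begin{proof}
We use induction on $k$, and measure time in the units of the copy. No two jobs
of $J_0$ can share a machine, since $3/2>1+\varepsilon$.

Consider $J_{k+1}$, with $\varepsilon\le\sigma'$. Let $X_A$ and $X_B$ be the
machine sets of the copies $A$ and $B$. The induction hypothesis applies to $A$,
and it applies to $B$ conditioned on any outcome of $A$. So both sets have
expected size at least $h(1+k/2)$.

Now condition on $A$ and $B$. This fixes $X_A$ and $X_B$, whatever the coin
shows. Let $X_Z$ be the set of machines that receive $Z$ on heads. Two jobs of
$Z$ need $2(3\lambda-\sigma')>3\lambda(1+\varepsilon)$ work, so $|X_Z|=h$.
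By~(b), a live job $j$ of $B$ has remaining work at time $\tau_B$ at least
\[
p_j-(1+\varepsilon)(\tau_B-r_j)\ge\lambda\sigma-\varepsilon\lambda ,
\]
and this work must be done within the window of $Z$. If $j$ shared a machine with
a job of $Z$, that machine would have to do at least
\[
(3\lambda-\lambda\sigma/4)+(\lambda\sigma-\varepsilon\lambda)
>3\lambda(1+\varepsilon)
\]
work in time $3\lambda$. The strict inequality holds because
$\varepsilon\le\sigma^2/32<3\sigma/16$. Hence $X_B\cap X_Z=\emptyset$, and the
expectation of $|X|$ over the coin is
\[
\frac{|X_A\cup X_B|+|X_A\cup X_Z|}{2}
=\frac{|X_A\cup X_B\cup X_Z|+|X_A|}{2}
\ge\frac{|X_A|+|X_B|+h}{2}.
\]
Taking the expectation over $A$ and $B$ completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $k$ be the largest positive integer with $m2^k\le n$ and
$1/\sigma_k\le\min\{P,1/\varepsilon\}$, or $k=0$ if there is none. Then
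$\varepsilon\le\sigma_k$, and by Lemma~\ref{lem:structure} every outcome of $J_k$
has the required properties. (In $J_0$ all processing times are equal.) Since
$k+1$ violates one of the conditions, the minimum in the theorem is at most
$k+4$. By Lemma~\ref{lem:force}, every deterministic algorithm uses at least
$h(1+k/2)\ge m(k+4)/12$ machines in expectation on $J_k$. By averaging, every
randomized algorithm uses this many in expectation on some fixed outcome.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:speed}]
For necessity, apply Theorem~\ref{thm:lower} with $n$ and $P$ large. For
sufficiency, divide all processing times by $1+\varepsilon$. The optimum does not
increase, and now $\rho\ge\varepsilon/(1+\varepsilon)$. Apply
Theorem~\ref{thm:upper}.
\end{proof}

\section{The Credit Rule}\label{sec:credit}

It remains to prove the lemma used in Subsection~\ref{sec:tight}.

\lemcredit*

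Let $C_k$ be the set of jobs covered by job $k$. For a set $T$ of jobs define
\[
b_k=18m\ell_k,\qquad g_k(T)=\big(w(T\cap C_k)-b_k\big)^+ .
\]
Informally, $b_k$ bounds the total window length of short jobs that a feasible
schedule can serve while $k$ waits. The excess $g_k(T)$ competes with $k$ for
machines.

\begin{lemma}\label{lem:opt}
For every set $T$ of jobs, $\sum_kg_k(T)\le K\,w(T)$.
\end{lemma}

\begin{proof}
Fix a feasible schedule on $m$ machines, and let $R_i$ be the set of times at
which it runs $i$, so that $|R_i|=p_i$. Let
$C_k'=\{i\in C_k:8w_i\le\ell_k\}$. Every $i\in C_k\setminus C_k'$ satisfies
$i\to k$. Hence
\[
w(T\cap C_k)\le\sum_{i\in T:\,i\to k}w_i
+\sum_{i\in T}\frac{w_i}{p_i}|R_i\cap R_k|
+\sum_{i\in C_k'}\frac{w_i}{p_i}|R_i\setminus R_k| .
\]
For $i\in C_k'$, the set $R_i\setminus R_k$ lies in
$[r_k,d_k+\ell_k/8)\setminus R_k$, which has length $9\ell_k/8$. At most $m$ jobs
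run at any time, and $w_i/p_i<16$. So the third sum is at most
$16m\cdot9\ell_k/8=b_k$, and $g_k(T)$ is at most the first two sums. Now sum over
$k$. The first sums contribute at most $560m\,w(T)$ by
Observation~\ref{obs:sparse}. The second sums contribute at most $m\,w(T)$,
because $\sum_k|R_i\cap R_k|\le mp_i$.
\end{proof}

For sets $S$ and $U$ of jobs and an integer $x$, possibly negative, let
\[
H(S,U,x)=\max_{T\subseteq U}\Big\{\sum_{k\in S}g_k(T)-x\,w(T)\Big\}.
\]
For $i\in U$, let $\partial_iH(S,U,x)=H(S,U,x)-H(S,U\setminus\{i\},x)$.

\begin{lemma}\label{lem:mono}
If $S\subseteq S'$, $i\in U\subseteq U'$ and $x\ge x'$, then
$\partial_iH(S,U,x)\le\partial_iH(S',U',x')$.
\end{lemma}

\begin{proof}
Let $f$ and $f'$ be the functions of $T$ that are maximized for $(S,x)$ and for
$(S',x')$. Each $g_k$ is a non-decreasing convex function of a sum of nonnegative
weights, so it is non-decreasing and supermodular. Hence $f$ is supermodular and
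$f'-f$ is non-decreasing. Let $A$ maximize $f$ over the subsets of $U$, and let
$B$ maximize $f'$ over the subsets of $U'\setminus\{i\}$. Then
\begin{align}
H(S',U',x')+H(S,U\setminus\{i\},x)
&\ge f'(A\cup B)+f(A\cap B)\label{eq:m1}\\
&\ge f(A\cup B)+f(A\cap B)+(f'-f)(B)\label{eq:m2}\\
&\ge f(A)+f'(B)\label{eq:m3}\\
&=H(S,U,x)+H(S',U'\setminus\{i\},x').\nonumber
\end{align}
Inequality~\eqref{eq:m1} holds because $A\cup B\subseteq U'$ and
$A\cap B\subseteq U\setminus\{i\}$. Inequality~\eqref{eq:m2} uses the
monotonicity of $f'-f$, and~\eqref{eq:m3} uses the supermodularity of $f$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:credit}]
For $q\ge j$, let $U_j^q=\{k\le q:\ r_k-w_k\ge r_j\}$. A job stays in this set
after it has finished. Define
\[
G_j^q(x)=H(\{k:k>j\},U_j^q,x),\qquad
\hat G_j^q(x)=H(\{k:k\ge j\},U_j^q,x).
\]
The potential of $j$ after arrival $q$, and the credits, are
\[
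\Phi_j^q=\sum_{x=-K+1}^{K}\min\big\{b_j,\ G_j^q(x-1)-G_j^q(x)\big\},
\qquad
c_j(i)=\frac{\Phi_j^i-\Phi_j^{i-1}}{K^2}.
\]
A job covers only later jobs, so $g_k$ vanishes on subsets of $U_j^q$ when
$k\ge q$. Thus $\Phi_j^q$ depends only on the first $q$ jobs. Each value
$G_j^q(x)$ is the maximum of a supermodular function and can be computed in
polynomial time~\cite{GLS81}. There are $2K+1$ such values, and $K=O(n)$ in every
copy started in Subsection~\ref{sec:remove}.

Fix an arrival $i$. For $j<i$, let
\[
D_j(x)=G_j^i(x)-G_j^{i-1}(x),\qquad
\hat D_j(x)=\hat G_j^i(x)-\hat G_j^{i-1}(x),
\]
and let $\varphi_j(x)$ be the change in the term of $\Phi_j$ with index $x$. Then
$K^2c_j(i)=\sum_x\varphi_j(x)$.

\emph{Nonnegativity and part (i).} If $i\notin U_j^i$, then nothing changes.
Otherwise $U_j^{i-1}=U_j^i\setminus\{i\}$, and Lemma~\ref{lem:mono} gives
$D_j(x-1)\ge D_j(x)$. In both cases $\varphi_j(x)\ge0$, so $c_j(i)\ge0$. Since
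$G_j^q$ is non-increasing in $x$, we have $0\le\Phi_j^q\le2Kb_j$. The credits of
$j$ therefore sum to at most $2b_j/K=36\ell_j/561\le\ell_j/8$.

\emph{Part (ii).} Let $j$ cover $i$. Then $i\in U_j^i$. Moreover
$U_j^i\subseteq C_j$, since every $k\le i$ has $r_k\le r_i<d_j$. So
$g_j(T)=\max\{0,w(T)-b_j\}$ for all $T\subseteq U_j^i$. For $q\in\{i-1,i\}$ this
gives
\[
\hat G_j^q(x)=\max\big\{G_j^q(x),\ G_j^q(x-1)-b_j\big\}
=G_j^q(x-1)-\min\big\{b_j,\ G_j^q(x-1)-G_j^q(x)\big\}.
\]
Subtracting the two identities, we obtain
\begin{equation}\label{eq:step}
\varphi_j(x)=D_j(x-1)-\hat D_j(x)\qquad(-K<x\le K).
\end{equation}
At the two ends of the range,
\begin{equation}\label{eq:ends}
D_j(-K)\ge Kw_i\qquad\text{and}\qquad\hat D_j(K)=0 .
\end{equation}
The first holds because adding $i$ to a set that attains $G_j^{i-1}(-K)$ gains at
least $Kw_i$. The second holds because $\hat G_j^q(K)=0$ by
Lemma~\ref{lem:opt}.

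If $j'<j$ also covers $i$, then $U_j^i\subseteq U_{j'}^i$ and
$\{k:k\ge j\}\subseteq\{k:k>j'\}$. So Lemma~\ref{lem:mono} gives
\begin{equation}\label{eq:nested}
\hat D_j(x)\le D_{j'}(x).
\end{equation}
Consequently, any $2K$ jobs $k_1>k_2>\dots>k_{2K}$ that cover $i$ satisfy
\begin{align}
\sum_{a=1}^{2K}\varphi_{k_a}(a-K)
&=\sum_{a=1}^{2K}\big[D_{k_a}(a-1-K)-\hat D_{k_a}(a-K)\big]\label{eq:t1}\\
&\ge D_{k_1}(-K)-\hat D_{k_{2K}}(K)\label{eq:t2}\\
&\ge Kw_i.\label{eq:t3}
\end{align}
Equality~\eqref{eq:t1} is~\eqref{eq:step}. Inequality~\eqref{eq:t2} holds because
$\hat D_{k_a}(a-K)\le D_{k_{a+1}}(a-K)$ for $a<2K$ by~\eqref{eq:nested}.
Inequality~\eqref{eq:t3} is~\eqref{eq:ends}.

Finally, let $j_1>\dots>j_{4K}$ be any $4K$ jobs that cover $i$. Apply the last
bound with $k_a=j_{s+a}$ for each $s=0,\dots,2K-1$, and add the results. A pair
of a job and an index $x$ determines $a$ and $s$, so no term $\varphi_j(x)$
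occurs twice. All terms $\varphi_j(x)$ are nonnegative. Hence
\[
K^2\sum_{a=1}^{4K}c_{j_a}(i)\ge2K\cdot Kw_i ,
\]
and one of these $4K$ jobs receives at least $w_i/(2K)$. This proves~(ii).
\end{proof}

\section{Discussion and Open Problems}

Our bounds match up to constant factors, which we have not tried to optimize and
which are large. The credit rule also solves many supermodular maximization
problems at each arrival. The rest of the algorithm uses the rule only through
the two guarantees of Lemma~\ref{lem:credit}, so a simpler or faster rule with
these guarantees could replace it directly.

Theorem~\ref{thm:speed} settles the trade-off when the speed is close to $1$. At
the other end, the least speed that suffices with exactly $m$ machines is not
determined by our results; it is at most $3+2\sqrt2$~\cite{CLT05}. It would also
be interesting to extend Theorem~\ref{thm:upper} to machines of different speeds,
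where the laxity of a job depends on its assignment.

\appendix
\section{A Counterexample for Plain First-Fit}\label{app:naive}

\begin{lemma}
Consider the algorithm that assigns each job to the first machine that can still
meet all its deadlines. For every even $n$, it uses $n/2$ machines on a laminar
instance of $n$ jobs that is feasible on two machines.
\end{lemma}

\begin{proof}
The instance has $n/2$ rounds. Round $q$ has an interval $W_q=[t,t+4\lambda)$,
starting with $W_1=[0,1)$. It releases a long job with window $W_q$ and
processing time $3\lambda$, and a short job with window $[t,t+\lambda)$ and
processing time $\lambda$. The next interval is
$W_{q+1}=[t+\lambda,t+2\lambda)$.

By induction, machines $1,\dots,q-1$ have no spare time in $W_q$. So both jobs of
round $q$ go to machine $q$, which then has no spare time in $W_q$ either.
Offline, one machine runs all the short jobs, whose windows are disjoint. A
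second machine runs the long job of each round $q$ during
$W_q\setminus W_{q+1}$.
\end{proof}

\end{document}
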